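\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Completeness in Bounded Dimension:\\ Queries, Circuits and Traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
String diagrams that denote the same matrix in every finite-dimensional model are equal. In database terms, conjunctive queries that are equivalent under bag semantics are isomorphic. The standard proofs use a model that grows with the diagram, and Selinger asked whether a fixed dimension is enough. This was unknown even for the simplest closed diagrams, the traces of products of matrices.

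We show that for circuits the dimension can be bounded by the width alone. Two circuits on $m$ wires, of any depth and over any signature, open or closed by feedback, are equal as soon as they agree in dimension $12m^2+m$. For traces of words, dimension $6$ suffices. We deduce that the characters of $\SL_{12}(\C)$ separate the conjugacy classes of every free group, which settles a question of Lawton, Louder and McReynolds. It follows that non-conjugate elements of a free group are separated in a quotient of polynomial size. For arbitrary conjunctive queries, on the other hand, no fixed dimension is complete.
\end{abstract}

\section{Introduction}

Graphical Conjunctive Queries (GCQ)~\cite{gcq} present conjunctive queries as string diagrams. Besides their relational semantics, these diagrams have an interpretation in spans of sets, which keeps track of multiplicities as SQL does. A span of finite sets is a matrix of natural numbers, and for matrices the diagrammatic equations are complete: two terms that always denote the same matrix have isomorphic hypergraphs. This fact has been established in combinatorics~\cite{lovasz}, in database theory~\cite{cv}, and for traced, dagger compact closed and hypergraph categories~\cite{hhp,selinger,kissinger}. Each proof, like the completeness proof of~\cite{gcq}, builds a \emph{natural model} out of the diagram itself. The \emph{dimension} of this model, that is, the number of values that a wire can carry, grows with the diagram.

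To see why a small model may fail, consider two queries that count closed walks:
\[
\phi=\tr(AABBAB)\qquad\text{and}\qquad\psi=\tr(AABABB).
\]
Their diagrams are different cycles. Yet $\phi=\psi$ for all $2\times2$ matrices, as Par\'e observed (see~\cite{selinger}). Dimension $3$ tells them apart. Take $A=\diag(x,y,z)$ and $B=(I+\varepsilon C)A$, where $C$ is the cyclic shift. The coefficients of $\varepsilon^3$ in $\phi$ and $\psi$ are
\[
xy^2z^3+yz^2x^3+zx^2y^3\qquad\text{and}\qquad x^2yz^3+y^2zx^3+z^2xy^3 .
\]
Their exponents are the \emph{gaps} between the three occurrences of $B$, in cyclic order. A model with three values has measured distances that may be much larger than three.

Selinger~\cite{selinger} asked whether his completeness theorem survives when the dimension is fixed. The case of a single loop has its own history in group theory. Horowitz~\cite{horowitz} constructed arbitrarily large families of non-conjugate words with the same trace in $\SL_2$. Whether such \emph{trace-equivalent} words exist in every dimension is the problem studied in~\cite{llm} (see also~\cite{anderson}), and to our knowledge it has remained open.

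\smallskip
Our main contribution is \emph{completeness in bounded dimension for circuits of any fixed width} (Theorem~\ref{thm:main}). The bound does not depend on the number of boxes, on their arities or on the signature. For a single loop, dimension $6$ is enough (Theorem~\ref{thm:words}).

\smallskip
As a consequence we solve the group-theoretic problem: a free group has no non-conjugate trace-equivalent pairs in $\SL_{12}$ (Theorem~\ref{thm:free}). We also show that some restriction on diagrams is necessary, since for the full language GCQ no bound exists (Proposition~\ref{prop:nobound}). The table summarises the results.

\begin{center}
\begin{tabular}{l|l|l}
diagrams & complete dimension & \\ \hline
traces of words & $6$ & Theorem~\ref{thm:words}\\ \hline
traces of words with inverses & $12$ & Theorem~\ref{thm:free}\\ \hline
circuits on $m$ wires and their traces & $12m^2+m$ & Corollary~\ref{cor:width}\\ \hline
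all conjunctive queries & none & Proposition~\ref{prop:nobound}
\end{tabular}
\end{center}

We recall the semantics in Section~\ref{sec:models}, where we also give the negative result. Section~\ref{sec:circuits} describes closed circuits as pairs of permutations and states the main theorem. In Section~\ref{sec:invariants} we generalise the example above, and show that small models compute every symmetric polynomial of low degree in the wiring of a circuit. Section~\ref{sec:completeness} shows that these polynomials determine the circuit. The key input is a theorem from crystallography, due to Gr\"unbaum and Moore~\cite{gm}, on recovering a periodic pattern from its autocorrelations. Free groups are treated in Section~\ref{sec:groups}.

We do not settle Selinger's question for diagrams of unbounded width, and we do not claim that our constants are optimal. Section~\ref{sec:discussion} returns to both points and discusses related work.

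\medskip
\noindent\textbf{Preliminaries.}
We assume some familiarity with string diagrams, although the proofs use only the underlying hypergraphs. We write $[d]$ for $\{1,\dots,d\}$ and $\Z_L$ for the integers modulo $L$. For a statement $\varphi$, the number $\mathbf 1[\varphi]$ is $1$ if $\varphi$ holds and $0$ otherwise. The proof of the Gr\"unbaum--Moore theorem is recalled in the Appendix.

\section{Models of bounded dimension}\label{sec:models}

Fix a monoidal signature $\Sigma$, and let $\Sigma_{k,l}$ be its set of symbols with $k$ inputs and $l$ outputs. A \emph{hypergraph} $G$ has a finite set $V_G$ of vertices and a finite set of hyperedges. Each hyperedge $e$ has a label $R(e)\in\Sigma_{k,l}$, a source $s(e)\in V_G^k$ and a target $t(e)\in V_G^l$. Closed GCQ terms, modulo the laws of symmetric monoidal categories and special Frobenius bimonoids, are the same as hypergraphs up to isomorphism. Open terms are hypergraphs with interfaces~\cite{rewriting,gcq}.

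\begin{definition}
A \emph{model of dimension $d$} assigns to each $R\in\Sigma_{k,l}$ a matrix $T_R\colon[d]^k\times[d]^l\to\N$. The \emph{value} of $G$ in this model is
\[
Z_G(T)=\sum_{h\colon V_G\to[d]}\ \prod_{e}T_{R(e)}\bigl(h(s(e)),\,h(t(e))\bigr).
\]
We write $G\equiv_dH$ if $Z_G(T)=Z_H(T)$ for all models of dimension $d$.
\end{definition}

Such a model is a database with $d$ domain elements in which rows may be repeated, and $Z_G(T)$ is the answer to the query $G$ under bag semantics. We call the elements of $[d]$ \emph{states}.

The value $Z_G$ is a polynomial with integer coefficients in the matrix entries, and polynomials that agree on all natural numbers coincide. So if $G\equiv_dH$, then the values also agree when the entries lie in any commutative ring. We shall use entries that are themselves polynomials.

For arbitrary queries the size of the natural model cannot be reduced.

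\begin{proposition}\label{prop:nobound}
For every $n\ge2$ there are non-isomorphic hypergraphs $G_n,H_n$ with $n$ vertices such that $G_n\equiv_dH_n$ for all $d<n$.
\end{proposition}
\begin{proof}
Take $R,S\in\Sigma_{n,0}$. Both hypergraphs have vertex set $[n]$ and one $S$-hyperedge, with source $(1,\dots,n)$. In $G_n$ there is an $R$-hyperedge with source $(\pi(1),\dots,\pi(n))$ for every even permutation $\pi$. In $H_n$ there is one for every odd permutation. An isomorphism would preserve the $S$-hyperedge, so it would be the identity on vertices, which is impossible.

If $d<n$, every $h\colon[n]\to[d]$ satisfies $h\theta=h$ for some transposition $\theta$. The map $\pi\mapsto\theta\pi$ is a bijection from even to odd permutations, and $h\theta\pi=h\pi$. Hence $h$ contributes the same product to both values.
\end{proof}

The counterexample relies on a variable being shared by many atoms. We now turn to diagrams that use no copying.

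\section{From circuits to permutations}\label{sec:circuits}

A symbol is \emph{balanced} if it belongs to $\Sigma_{k,k}$ for some $k\geq1$. A \emph{circuit on $m$ wires} is a term with $m$ inputs and $m$ outputs, built from balanced symbols, identities and symmetries by composition and monoidal product. Its \emph{trace} is obtained by feeding each output back to the corresponding input. This leads to the following class of hypergraphs.

\begin{definition}
A \emph{closed circuit} is a hypergraph with balanced labels in which every vertex occurs exactly once among the sources and exactly once among the targets.
\end{definition}

Every vertex of a closed circuit is $s(e)_i$ for a unique hyperedge $e$, of some arity $k$, and a unique $i\in[k]$. We can therefore define
\[
\sigma(s(e)_i)=t(e)_i,\qquad \tau(s(e)_i)=s(e)_{i+1},\qquad \lambda(s(e)_i)=(R(e),i),
\]
where $i+1$ is read cyclically in $[k]$. The permutation $\sigma$ follows a wire straight through a box, and the permutation $\tau$ moves to the next input of the same box. The hyperedges are the cycles of $\tau$, and their targets are given by $\sigma$. So two closed circuits are isomorphic iff some bijection between their vertices commutes with $\sigma$ and $\tau$ and preserves $\lambda$.

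\begin{definition}
The \emph{threads} of a closed circuit are the cycles of $\sigma$. Its \emph{components} are the orbits of the group generated by $\sigma$ and $\tau$.
\end{definition}

\begin{example}\label{ex:word}
A nonempty word $u$ over $\Sigma_{1,1}$ determines a closed circuit $G_u$ with one thread. Its value is $\tr u(T)$, the trace of the product of the matrices named by the letters of $u$. Two words give isomorphic circuits iff they are cyclic shifts of one another.
\end{example}

We can now state the two completeness theorems, which are proved in the next two sections.

\begin{theorem}\label{thm:main}
Let $m\ge1$ and $d=12m^2+m$. Let $G$ and $H$ be closed circuits, and suppose that $G$ has at most $m$ threads. If $G\equiv_dH$, then $G\cong H$.
\end{theorem}

\begin{theorem}\label{thm:words}
Let $u,v$ be nonempty words over any alphabet. If $\tr u(T)=\tr v(T)$ for every assignment $T$ of $6\times6$ matrices to the letters, then $v$ is a cyclic shift of $u$.
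\end{theorem}

\begin{corollary}\label{cor:width}
Let $c,c'$ be circuits on $m\ge1$ wires and let $d=12m^2+m$.
\begin{enumerate}
\item If the traces of $c$ and $c'$ agree in every model of dimension $d$, then these traces are equal as string diagrams.
\item If $c$ and $c'$ denote the same matrix in every model of dimension $d$, then $c$ and $c'$ are equal as string diagrams.
\end{enumerate}
\end{corollary}
\begin{proof}
The trace of $c$ is a closed circuit, together with an isolated vertex for each loop that meets no box. Consider the model whose matrices have entry $1$ when all indices equal $1$, and $0$ elsewhere. Its value is $d^{\,i}$, where $i$ is the number of isolated vertices. So both traces have the same number of isolated vertices, and we may cancel them. Every thread passes through one of the $m$ feedback wires, so Theorem~\ref{thm:main} applies.

For the second item, apply the first to $c\,;S$ and $c'\,;S$, where $S\in\Sigma_{m,m}$ is a fresh symbol. An isomorphism of their traces matches the two $S$-hyperedges. Deleting these leaves an isomorphism of hypergraphs with interfaces.
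\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also covers diagrams of large width, since one thread may wind through many boxes in an arbitrary pattern. It applies to circuits with daggers as well. Indeed, a polynomial in complex entries and their conjugates vanishes identically only if it is the zero polynomial, so a box and its adjoint can be treated as unrelated symbols.
\end{remark}

\section{Invariants of low degree}\label{sec:invariants}

In this section $d\geq2$, and $G,H$ are nonempty closed circuits with $G\equiv_dH$. We consider only the finitely many symbols that occur in $G$ or $H$.

If every symbol is interpreted as an identity matrix, the value of a closed circuit with $n$ threads is $d^{\,n}$. So $G$ and $H$ have the same number of threads, which we call $n$.

Let $\Theta$ be the set $V_G$ equipped with the permutation $\sigma$ alone. It records the threads of $G$ and forgets the boxes.

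\begin{definition}
A \emph{condition} is an expression $\lambda(p)=l$ or $\tau(p)=p'$, where $p,p'\in\Theta$ and $l$ is a pair $(R,i)$. Let $K$ be a closed circuit. A map $b$ from a subset of $\Theta$ to $V_K$ \emph{satisfies} these conditions if $\lambda_K(b(p))=l$, or $\tau_K(b(p))=b(p')$, respectively. For a set $\Phi$ of conditions, $N_\Phi(K)$ is the number of bijections $b\colon\Theta\to V_K$ that commute with $\sigma$ and satisfy $\Phi$.
\end{definition}

The next lemma generalises the example of the Introduction. Its model places a few marks on the threads. The state of a wire records the last mark passed, and a variable attached to that state measures the distance to the next mark.

\begin{lemma}[Marking lemma]\label{lem:marking}
Let $M\subseteq\Theta$ meet every thread and contain every point mentioned in $\Phi$. If $|M|\le d$, then $N_\Phi(G)=N_\Phi(H)$.
\end{lemma}
\begin{proof}
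For $p\in M$ let $\ell(p)\ge1$ be least such that $p^+:=\sigma^{\ell(p)}(p)$ lies in $M$. The map $p\mapsto p^+$ is a permutation of $M$ with $n$ cycles. We write $p\mapsto p^-$ for its inverse.

We define a model whose entries are polynomials in indeterminates $x_p,y_p$, for $p\in M$. Regard $M$ as a subset of $[d]$, and let every entry that involves another state be zero. For $R\in\Sigma_{k,k}$, call a partial function $\alpha$ from $[k]$ to $M$ \emph{admissible} if, whenever $\alpha(i)=p$,
\begin{itemize}
\item every condition $\lambda(p)=l$ in $\Phi$ has $l=(R,i)$, and
\item every condition $\tau(p)=p'$ in $\Phi$ has $p'=\alpha(i+1)$, with $i+1$ read cyclically.
\end{itemize}
For $a,a'\in M^k$ put $T_R(a,a')=\sum_{\alpha\text{ admissible}}\prod_{i=1}^k w_i$, where
\[
w_i=\begin{cases}
x_{a_i}\,\mathbf 1[a_i=a_i'] & \text{if $\alpha(i)$ is undefined,}\\
y_p\,x_p\,\mathbf 1[a_i=p^-\text{ and }a_i'=p] & \text{if $\alpha(i)=p$.}
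\end{cases}
\]

Let $K$ be $G$ or $H$, and expand $Z_K(T)$. A term consists of a state for each vertex and an admissible $\alpha$ for each hyperedge $e$. When $\alpha(i)=p$, we say that the vertex $s(e)_i$ carries the mark $p$. Consider the nonzero terms in which every $y_p$ has exponent one. In such a term each $p\in M$ marks exactly one vertex $b(p)$. The resulting map $b\colon M\to V_K$ is injective, and admissibility says precisely that $b$ satisfies $\Phi$.

Along a thread the state changes only at marks. After the mark $p$ the state is $p$, and a mark $q$ can only be entered in state $q^-$. So the next mark after $p$ is $p^+$. Thus each of the $n$ cycles of $p\mapsto p^+$ occupies its own thread of $K$, in the correct cyclic order. Since $K$ has exactly $n$ threads, all of them are marked, and $b$ determines the state of every vertex. Conversely, every injection $b$ that satisfies $\Phi$ and places $p^+$ next after $p$, for all $p$, gives exactly one such term.

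In this term the exponent of $x_p$ is the distance from $b(p)$ to $b(p^+)$ along their thread. These distances equal $\ell(p)$ for all $p$ iff $b$ extends to a bijection $\Theta\to V_K$ that commutes with $\sigma$, and the extension is then unique. Hence $N_\Phi(K)$ is the coefficient of $\prod_{p\in M}y_p\,x_p^{\ell(p)}$ in $Z_K(T)$. The lemma follows from $Z_G(T)=Z_H(T)$.
\end{proof}

Suppose that $n\le d$. Take $\Phi=\emptyset$ and let $M$ contain one point of each thread. Then $N_\emptyset(H)=N_\emptyset(G)>0$. After renaming its vertices, we may therefore assume that $H$ is also a circuit \emph{on $\Theta$}: it has the same vertices and the same $\sigma$ as $G$.

Let $\Gamma$ be the group of permutations of $\Theta$ that commute with $\sigma$. It acts on the circuits on $\Theta$ by renaming vertices. For each condition $\varphi$ introduce a variable $X_\varphi$. Its value at a circuit $K$ on $\Theta$ is $1$ if the identity map satisfies $\varphi$ in $K$, and $0$ otherwise.

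\begin{definition}
An \emph{invariant} is a polynomial $P$ over $\Q$ in the variables $X_\varphi$ such that $P(\beta K)=P(K)$ for all $\beta\in\Gamma$ and all circuits $K$ on $\Theta$.
\end{definition}

\begin{proposition}\label{prop:invariants}
Let $P$ be an invariant of degree at most $D$. Then $P(G)=P(H)$ in each of the following cases:
\begin{enumerate}
\item $2D+n\le d$;
\item $n=1$, $D\le d$, and $P$ involves only conditions of the form $\lambda(p)=l$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $P(K)=|\Gamma|^{-1}\sum_{\beta\in\Gamma}P(\beta^{-1}K)$. The sum of a monomial over $\Gamma$ is $N_\Phi(K)$, where $\Phi$ is the set of conditions occurring in the monomial. So $P(K)$ is a fixed linear combination of numbers $N_\Phi(K)$ with $|\Phi|\le D$.

In the first case $\Phi$ mentions at most $2D$ points, and $n$ further points suffice to meet every thread. In the second it mentions at most $D$ points, and any nonempty set meets the only thread. In both cases Lemma~\ref{lem:marking} applies.
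\end{proof}

\section{Completeness for circuits}\label{sec:completeness}

It remains to recover a circuit from its invariants of low degree. The difficulty is that a thread has no origin, so an invariant averages over all of its rotations.

For $f\colon\Z_L\to\Q$, an \emph{autocorrelation of order $j$} is a sum
\[
\sum_{t\in\Z_L}f(t+s_1)\cdots f(t+s_j),
\]
determined by a choice of $s_1,\dots,s_j\in\Z_L$, not necessarily distinct.

\begin{lemma}[Gr\"unbaum and Moore~\cite{gm}]\label{lem:gm}
If $f,g\colon\Z_L\to\Q$ have the same autocorrelations of orders $1$ to $6$, then $g$ is a translate of $f$.
\end{lemma}

The order $6$ does not depend on $L$. This is an arithmetic fact: the proof uses that the values are rational, through the Galois action on their Fourier transform.

\begin{proof}[Proof of Theorem~\ref{thm:words}]
By Example~\ref{ex:word} we have $G_u\equiv_6G_v$. By Section~\ref{sec:invariants} the words have the same length $L$, and we may regard both circuits as circuits on $\Theta=\Z_L$ with $\sigma(t)=t+1$. The group $\Gamma$ consists of the translations.

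Choose distinct integers $z_l$ for the labels $l$, and put $f_K(t)=\sum_l z_l\,X_{\lambda(t)=l}(K)$. An autocorrelation of $f_K$ of order at most $6$ is an invariant of degree at most $6$ that involves only $\lambda$. By Proposition~\ref{prop:invariants}(2) it has the same value on $G_u$ and $G_v$. By Lemma~\ref{lem:gm}, $f_{G_v}$ is a translate of $f_{G_u}$. So $v$ is a cyclic shift of $u$.
\end{proof}

For general circuits we label each vertex with a number that describes its entire component, as seen from that vertex. Since $\sigma$ and $\tau$ are permutations, this label can be taken to be a polynomial of low degree.

\begin{lemma}\label{lem:rooted}
Let $G_0$ be a component of $G$ with at most $m$ threads, and let $p_0$ be one of its vertices. For each $t\in\Theta$ there is a polynomial of degree at most $m$ in the variables $X_\varphi$, with integer value $f_K(t)$ at a circuit $K$ on $\Theta$, such that:
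\begin{enumerate}
\item $f_{\beta K}(\beta t)=f_K(t)$ for all $\beta\in\Gamma$;
\item $f_K(t)=f_G(p_0)$ iff some isomorphism from $G_0$ onto a component of $K$ sends $p_0$ to $t$;
\item in that case $f_K(\sigma^st)=f_G(\sigma^sp_0)$ for all $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta_0\subseteq\Theta$ be the vertex set of $G_0$. Since $G_0$ is connected, there is a set $\Phi_0$ of at most $m-1$ conditions $\tau(p)=p'$, all true in $G_0$, whose pairs $p,p'$ link the threads of $G_0$ into a spanning tree. Enumerate all conditions that mention only points of $\Theta_0$ as $\varphi_1,\dots,\varphi_r$, and define
\[
f_K(t)=\sum_b\ \mathbf 1[b\text{ satisfies }\Phi_0\text{ in }K]\cdot\sum_{i=1}^r2^i\,\mathbf 1[b\text{ satisfies }\varphi_i\text{ in }K].
\]
Here $b$ ranges over the injections $\Theta_0\to\Theta$ that commute with $\sigma$ and send $p_0$ to $t$. This range does not depend on $K$. For fixed $b$, the indicator that $b$ satisfies a given condition is one of the variables $X_\varphi$. So the degree is at most $m$. Item 1 follows by substituting $\beta b$ for $b$.

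At most one $b$ satisfies $\Phi_0$. Indeed, the value of $b$ at one point determines it on the whole thread of that point. Moreover, for a condition $\tau(p)=p'$ in $\Phi_0$, each of $b(p)$ and $b(p')$ determines the other, because $\tau_K$ is a bijection. The same argument shows that the image of such a $b$ lies in the component of $t$.

Thus $f_K(t)$ is zero if there is no such $b$, and otherwise its binary digits list the conditions that $b$ satisfies. For $K=G$ and $t=p_0$, the map $b$ is the inclusion, and $f_G(p_0)>0$. Hence $f_K(t)=f_G(p_0)$ iff $b$ exists and satisfies exactly the conditions true in $G_0$. This says that $b$ commutes with $\sigma$ and $\tau$ and preserves $\lambda$, that is, it is an isomorphism onto a component. This proves item 2.

Finally, $f_K(t)$ depends only on the component of $t$, with $t$ distinguished, up to isomorphism. This gives item 3.
\end{proof}

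We can now complete the argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The identity model shows that $G$ and $H$ have the same number $n\le m$ of threads, and we may assume that $n\geq1$. By Section~\ref{sec:invariants}, we may also assume that both are circuits on $\Theta$.

Fix a component $G_0$ of $G$ and a vertex $p_0$ of $G_0$. Let $C_0$ be the thread of $p_0$, let $L$ be its length, and take $f$ from Lemma~\ref{lem:rooted}. On any thread $C$ of length $L$, the restriction $f_K|_C$ is a function on $\Z_L$, well defined up to translation. Call $C$ \emph{good for $K$} if $f_K|_C$ is a translate of $f_G|_{C_0}$.

By items 2 and 3 of the lemma, $C$ is good for $K$ iff it is the image of $C_0$ under an isomorphism from $G_0$ onto a component of $K$. So the number of good threads for $K$ is $\kappa$ times the number of components of $K$ isomorphic to $G_0$. Here $\kappa\ge1$ is the number of images of $C_0$ under automorphisms of $G_0$.

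Let $K$ be $G$ or $H$, and let $C$ be a thread of length $L$ that is not good for $K$. By Lemma~\ref{lem:gm}, some autocorrelation of order at most $6$ distinguishes $f_K|_C$ from $f_G|_{C_0}$. There are finitely many such pairs $(K,C)$, and a vector space over $\Q$ is not a finite union of proper subspaces. So a single rational linear combination $F$ of autocorrelations of order at most $6$ works for all of them. Writing $\gamma=F(f_G|_{C_0})$, we obtain for $K\in\{G,H\}$ that
\[
F(f_K|_C)=\gamma\quad\text{iff}\quad C\text{ is good for }K.
\]

Now consider the polynomial in a new variable $\xi$
\[
\chi_K(\xi)=\prod_{C}\bigl(\xi-F(f_K|_C)\bigr),
\]
where $C$ ranges over the threads of length $L$. By item 1 of Lemma~\ref{lem:rooted}, acting on $K$ by an element of $\Gamma$ permutes the factors. So the coefficients of $\chi_K$ are invariants. Each $F(f_K|_C)$ has degree at most $6m$ and there are at most $m$ factors, so these invariants have degree at most $6m^2$. Since $2\cdot6m^2+n\le d$, Proposition~\ref{prop:invariants}(1) gives $\chi_G=\chi_H$.

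The multiplicity of the root $\gamma$ in $\chi_K$ is the number of good threads for $K$. Hence $G$ and $H$ have equally many components isomorphic to $G_0$. This holds for every component $G_0$ of $G$, and $G$ and $H$ have the same number of vertices. Therefore $G\cong H$.
\end{proof}

\section{Completeness for free groups}\label{sec:groups}

In Theorem~\ref{thm:words} distinct letters denote unrelated matrices, whereas in a group the letters $a$ and $a^{-1}$ are tied together. Doubling the dimension removes this dependence from the leading coefficient of the trace.

\begin{theorem}\label{thm:free}
Let $u,v$ be elements of a free group. If $\tr\rho(u)=\tr\rho(v)$ for every representation $\rho$ in $\SL_{12}(\C)$, then $u$ and $v$ are conjugate.
\end{theorem}
\begin{proof}
We may assume that the group has a finite basis, and that $u$ and $v$ are cyclically reduced words. Let $S$ consist of the basis elements and their inverses.

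We first pass from $\SL_{12}$ to $\GL_{12}$. Send one basis element to $\diag(z,\dots,z,z^{-11})$ and the others to the identity. A word with exponent sum $e$ in that element has trace $11z^e+z^{-11e}$, and this function of $z$ determines $e$. So $u$ and $v$ have the same exponent sums. Every invertible matrix is a scalar multiple of one of determinant $1$, and the scalars contribute the same factor to both traces. Hence the traces agree for all representations in $\GL_{12}(\C)$.

Choose pairwise non-parallel vectors $e_s\in\C^2$, for $s\in S$. Let $P_s$ be the projection onto the line of $e_s$ along the line of $e_{s^{-1}}$. Then
\[
P_s+P_{s^{-1}}=I,\qquad P_sP_{s^{-1}}=0,\qquad P_se_{s'}=c(s,s')\,e_s,
\]
where $c(s,s')\ne0$ unless $s'=s^{-1}$. For a nonempty cyclically reduced word $w=s_1\cdots s_L$ it follows that
\[
\mu(w):=\tr(P_{s_1}\cdots P_{s_L})=c(s_1,s_2)\,c(s_2,s_3)\cdots c(s_L,s_1)\ne0 .
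\]

Now take arbitrary matrices $T_s\in\GL_6(\C)$, one for each $s\in S$, with no relation imposed between $T_s$ and $T_{s^{-1}}$. For $z\ne0$ define, on $\C^2\otimes\C^6$,
\[
\rho(s)=z\,P_s\otimes T_s+z^{-1}\,P_{s^{-1}}\otimes\bigl(T_{s^{-1}}\bigr)^{-1}.
\]
Then $\rho(s)\rho(s^{-1})=(P_s+P_{s^{-1}})\otimes I=I$, so $\rho$ is a representation in $\GL_{12}(\C)$. The trace of $\rho(w)$ is a Laurent polynomial in $z$ of degree at most $L$, and the coefficient of $z^L$ is
\[
\mu(w)\,\tr(T_{s_1}\cdots T_{s_L}).
\]

When every $T_s$ is the identity, this coefficient is $6\mu(w)\neq0$. So $u$ and $v$ have the same length and, unless both are empty, $\mu(u)=\mu(v)$. Comparing coefficients again gives $\tr u(T)=\tr v(T)$ for all invertible $T_s$, and hence for all $6\times6$ matrices by density. By Theorem~\ref{thm:words}, applied to the alphabet $S$, the word $v$ is a cyclic shift of $u$.
\end{proof}

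Lawton, Louder and McReynolds~\cite{llm} showed that a bound of this kind would have the following consequences. We include the short arguments.

\begin{corollary}\label{cor:free}
Let $\mathbf F$ be a free group of finite rank $r$.
\begin{enumerate}
\item There is a single representation $\mathbf F\to\SL_{12}(\C)$ under which non-conjugate elements always have different traces.
\item Any two non-conjugate elements of length at most $L$ remain non-conjugate in a finite quotient of $\mathbf F$ of order $O(L^{144})$, where the constant depends only on $r$.
\end{enumerate}
\end{corollary}
\begin{proof}
For each non-conjugate pair, the representations that give it equal traces form a proper closed subset of the irreducible variety $\SL_{12}(\C)^r$. Countably many such subsets cannot cover the variety. This proves the first item.

For the second, let $A_1,\dots,A_r$ be $12\times12$ matrices of indeterminates and put $\delta=\prod_i\det A_i$. For non-conjugate $u,v$ of length at most $L$, the expression
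\[
\Delta=\delta^{L+1}\bigl(\tr u(A)-\tr v(A)\bigr)
\]
is a nonzero integer polynomial divisible by $\delta$. Its degree is $O(L)$ and its coefficients have size $2^{O(L)}$. The product of the primes between $x$ and $2x$ grows exponentially in $x$. So there is a prime $p=O(L)$, larger than the degree of $\Delta$, modulo which $\Delta$ is nonzero. Then $\Delta$ does not vanish at some point over $\mathbb F_p$. This point is a representation in $\GL_{12}(\mathbb F_p)$, a group of order less than $p^{144}$, in which $u$ and $v$ have different traces.
\end{proof}

\section{Discussion, related and future work}\label{sec:discussion}

We have shown that the matrix semantics of circuits is complete in a dimension that depends only on their width, and that the full language of~\cite{gcq} admits no fixed bound. The completeness theorems of Hasegawa, Hofmann and Plotkin~\cite{hhp}, Selinger~\cite{selinger} and Kissinger~\cite{kissinger} apply to more diagrams, but their dimension grows with the number of wire segments, and hence with the depth of a circuit.

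The closest antecedent of our marking lemma is the use of small nondeterministic automata to isolate monomials, by Arvind, Joglekar, Mukhopadhyay and Raja~\cite{ajmr}. Applied to the sum of the rotations of a word, their method gives a dimension logarithmic in its length. Lemma~\ref{lem:gm} is what removes the dependence on the length. It is due to Gr\"unbaum and Moore~\cite{gm}, and was extended to all finite abelian groups by Pebody~\cite{pebody}. Our contribution is to compute the required correlations in a fixed dimension, to lift them from cyclic words to circuits, and to transfer the result to free groups. The projections in Section~\ref{sec:groups} are an algebraic form of the classical ping-pong construction. The counterexample of Proposition~\ref{prop:nobound} is in the spirit of Tutte's rotors~\cite{tutte}, which also hide a change of wiring behind a symmetry.

Several questions remain. For traces of words, the least complete dimension lies between $3$ and $6$, and for free groups it lies between $3$ and $12$. We do not know whether it is $3$ in either case. For circuits we do not know whether the dependence on $m$ can be removed, which is what remains of Selinger's question in this setting. For general queries, the hypergraphs of Proposition~\ref{prop:nobound} have unbounded tree-width, so a bound in terms of tree-width is not excluded. Such a bound would be of interest for the equivalence problem for graph transducers, where Boja\'nczyk and Schmude~\cite{bs} have sought complete algebraic invariants of this kind.

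\appendix

\section{Proofs of Section~\ref{sec:completeness}}

We recall a proof of the theorem of Gr\"unbaum and Moore, so that the paper is self-contained.

\begin{proof}[Proof of Lemma~\ref{lem:gm}]
Let $\omega=e^{2\pi i/L}$ and $\hat f(a)=\sum_tf(t)\,\omega^{at}$, for $a\in\Z_L$. Suppose that $a_1+\dots+a_j=0$, with $1\le j\le6$. Multiply the autocorrelation given by $s_1,\dots,s_j$ by $\omega^{a_1s_1+\dots+a_js_j}$, and sum over all $s_1,\dots,s_j$. The result is $L\,\hat f(a_1)\cdots\hat f(a_j)$. Therefore
\[
\hat f(a_1)\cdots\hat f(a_j)=\hat g(a_1)\cdots\hat g(a_j).
\]
Taking $j=2$ gives $|\hat f|=|\hat g|$. So the two transforms have the same support $S=-S$, and the ratio $c=\hat g/\hat f$ on $S$ satisfies $c(-a)=c(a)^{-1}$. It follows that, for elements of $S$ and $j+l\le 6$,
\begin{equation}\tag{$*$}
a_1+\dots+a_j=b_1+\dots+b_l\quad\text{implies}\quad c(a_1)\cdots c(a_j)=c(b_1)\cdots c(b_l).
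\end{equation}
It suffices to extend $c$ to a character of $\Z_L$. Such a character has the form $a\mapsto\omega^{as}$, and then $g(t)=f(t-s)$.

Since $f$ is rational, the automorphism $\omega\mapsto\omega^k$ of $\Q(\omega)$ sends $\hat f(a)$ to $\hat f(ka)$, for every $k$ coprime to $L$. Hence, if $a\in S$, then $S$ contains every generator of the subgroup $C=\langle a\rangle$.

Every element of $2C$ is a sum of two generators of $C$. By the Chinese remainder theorem it is enough to check this for $C=\Z_{p^e}$. For odd $p$, write $x=k+(x-k)$ with $k\not\equiv0,x\pmod p$. For $p=2$ and even $x$, write $x=1+(x-1)$. Moreover, for each $x\in C$ at least one of $x$ and $x+a$ lies in $2C$, and so does at least one of $x$ and $x-a$. In particular, every element of $C$ is a sum of at most three generators.

Define $c_C(x)$ as the product of the values of $c$ on the terms of such a sum. By $(*)$ this is well defined and agrees with $c$ on the generators of $C$. Also $c_C(0)=c(a)c(-a)=1$. One of $x$ and $x+a$ is a sum of two generators, and the other is a sum of at most three. So $(*)$, applied to a relation with at most $2+3+1$ terms, gives $c_C(x+a)=c_C(x)\,c(a)$. Thus $c_C$ is a character of $C$.

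If $C$ and $C'$ are two subgroups generated by elements of $S$, then $c_C$ and $c_{C'}$ agree on $C\cap C'$, by $(*)$ with at most $3+3$ terms. For each prime $p$, the $p$-parts of these subgroups form a chain, since $\Z_L$ is cyclic. The restrictions of the characters $c_C$ to these $p$-parts are therefore all restrictions of the one on the largest member of the chain. Extend that character to the $p$-part of $\Z_L$. The product of these extensions over all primes $p$ is a character of $\Z_L$ that extends every $c_C$, and hence extends $c$.
\end{proof}

\end{document}
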